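\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{lemm}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\so}{\mathscr{O}}
\newcommand{\sh}{\mathscr{H}}
\newcommand{\sr}{\mathscr{R}}
\newcommand{\sn}{\mathscr{N}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
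\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Coker}{Coker}

\begin{document}
\title[Principal bundles over the affine space]
{On principal bundles over the non-archimedean affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the principal bundles over the $p$-adic analytic affine space, for every connected algebraic structure group $G$. If $G$ is affine they are all trivial, as in the theorems of Grauert and Raghunathan. Otherwise they are parametrized by entire functions. The main step is to show that, for affine $G$, a bundle on the unit ball becomes trivial on a smaller ball whose radius depends only on $G$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a field of characteristic $0$, complete for a non-trivial non-archimedean absolute value, and let $p\geq 0$ be its residue characteristic. Fix a complete algebraically closed extension $C$ of $K$ and, for $n\geq 1$, write $\A^n$ for the $n$-dimensional analytic affine space over $C$.

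If $G$ is an algebraic group and $X$ an analytic space, $H^1(X,G)$ stands for the set of isomorphism classes of principal $G$-bundles, or $G$-torsors, on $X$ for the \'etale topology\footnote{Analytic spaces and their \'etale topology are those of Berkovich~\cite{Be93}. For affine $G$, the proofs apply without change to the \'etale topology of rigid spaces.}. We determine this set for $X=\A^n$.

\begin{theo}\label{main}
Let $G$ be an algebraic group over $C$.

{\rm (i)} If $G$ is affine, every $G$-torsor on $\A^n$ is trivial.

{\rm (ii)} Assume that $p>0$ and that $G$ is connected. Let $A$ be the abelian variety obtained by dividing $G$ by its largest connected affine normal subgroup, and let $g=\dim A$. Then there are bijections
$$H^1(\A^n,G)\simeq H^1(\A^n,A)\simeq \big(\so(\A^n)/C\big)^{g}.$$
\end{theo}

\begin{rema}
{\rm (i)} The first assertion is the non-archimedean counterpart of two classical results:

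$\bullet$ holomorphic principal bundles on $\mathbf{C}^n$ are trivial (Grauert~\cite{Gra}),

$\bullet$ so are algebraic principal bundles with affine structure group on the affine space over an algebraically closed field of characteristic $0$ (Raghunathan~\cite{Ra78,Ra89}, extending the theorem of Quillen and Suslin).

\noindent Grauert's theorem holds for all complex Lie groups. The second assertion shows that its $p$-adic analogue fails for every connected algebraic group that is not affine.

{\rm (ii)} The closest earlier results concern $\GL_r$ and finite groups. Vector bundles were studied by Gruson~\cite{Gru} and by L\"utkebohmert~\cite{Lu77}, who proved that projective modules over Tate algebras are free. For finite $G$, assertion (i) follows from L\"utkebohmert's Riemann existence theorem~\cite{Lu93}. We know of no earlier proof for groups such as $\mathrm{O}_r$, $\mathrm{PGL}_r$ or $E_8$, whose torsors need not be locally trivial for the analytic topology. For the first two, the theorem says that every non-degenerate quadratic bundle on $\A^n$ has an orthonormal basis, and that every Azumaya algebra on $\A^n$ is a matrix algebra.

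{\rm (iii)} Assertion (i) is false in characteristic $p$, because of the covering $y^p-y=t$ of the affine line.
\end{rema}

If $F$ is a complete extension of $K$, let $\B^n_F(\rho)$ be the closed ball (polydisc) of radius $\rho$ and dimension $n$ over $F$, and set $\B^n_F=\B^n_F(1)$. An affine algebraic group $H$ over $F$ is \emph{totally isotropic} if each $F$-simple factor of the adjoint group of $H^\circ/R_u(H)$ contains a copy of $\Gm$. This is automatic if $F$ is algebraically closed. We deduce Theorem~\ref{main}~(i) from a uniform statement about closed balls:

\begin{theo}\label{ball}
Let $G$ be an affine algebraic group over $K$. There exists $\rho\in|K^*|$, $\rho\leq 1$, with the following property. Let $F$ be a complete extension of $K$, let $P$ be a $G$-torsor on $\B^n_F$, and let $P_0$ be its fibre at the origin. If $n=1$, or if the $F$-group $\Aut(P_0)$ is totally isotropic, then the restriction of $P$ to $\B^n_F(\rho)$ is isomorphic to $P_0\times\B^n_F(\rho)$.
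\end{theo}

\begin{rema}
{\rm (i)} The radius does not depend on $F$, $n$ or $P$. If $p>0$, one cannot take $\rho=1$ in general: consider the $\mu_p$-torsor $y^p=1+\lambda t$, with $|p|\leq|\lambda|<1$. For finite coverings of the disc, the existence of a uniform radius goes back to Dwork--Robba~\cite{DR} and L\"utkebohmert~\cite{Lu93}.

{\rm (ii)} The case $n=1$ corresponds to the theorem of Raghunathan and Ramanathan on the affine line~\cite{RR}. For $n\geq 2$, isotropy is already needed in the algebraic setting~\cite{Ra89}. Homotopy invariance up to a fixed loss of radius was proposed by Kerz, Saito and Tamme~\cite{KST} as the analytic form of the Bass--Quillen conjecture. Their question is about vector bundles on $X\times\B^1$, for any smooth affinoid $X$, and we do not address it.

{\rm (iii)} Theorem~\ref{ball} contains a uniform version of Krasner's lemma. Let $\lambda,\varpi\in K$ satisfy $|\lambda|=\rho$ and $0<|\varpi|<1$, and let $\mathfrak X$ be a smooth formal scheme over $\so_K$. If $x,x'\in\mathfrak X(\so_F)$ are congruent modulo $\lambda\varpi$, then \emph{every} $G$-torsor on the generic fibre of $\mathfrak X$ has isomorphic fibres at $x$ and $x'$. Indeed, the residue class of $x$ is an open unit ball, and $t\mapsto x+t(x'-x)/\lambda$ maps $\B^1_F$ into it.
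\end{rema}

\section{Tensors and norms}\label{tensors}

A torsor under a reductive group can be seen as a vector bundle equipped with a tensor. If the tensor is bounded on the unit disc, it varies little on a smaller disc, and the torsor is constant there. The problem is thus to find a basis in which the tensor is bounded by a constant depending only on the group. In this section we do this over a field.

\smallskip
\noindent{\it Conventions}. ---
We fix $\varpi\in K$ with $0<|\varpi|<1$. The ring of integers of a valued field $F$ is $\so_F$, its maximal ideal is $\mathfrak m_F$, and its residue field is $k_F$. Vectors, matrices and tensors are given the sup norm $|\cdot|$ of their coordinates, and Tate algebras the Gauss norm. An affine group $G$ over a field is called reductive if $G^\circ$ is; it need not be connected.

\smallskip
\noindent{\it Torsors as tensors}. ---
Let $G$ be a reductive group over $K$. Embed it in $\GL_r=\GL(V)$, with $V=K^r$. The quotient $Y=\GL_r/G$ is smooth and affine. Hence it has a closed equivariant embedding in a representation $W$ of $\GL_r$, and we can take for $W$ a finite direct sum of spaces $V^{\otimes a}\otimes (V^\vee)^{\otimes b}$. Let $w$ be the largest of the exponents $a$, and let $y_0\in Y(K)\subset W$ be the base point.

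The map $\GL_r\to Y$ is smooth and surjective, so it has a section over a surjective \'etale $Y$-scheme $Y'$ of finite type. This has two consequences:

$\bullet$ A $G$-torsor, on a $K$-scheme or on a good analytic space, amounts to a pair $(E,y)$, where $E$ is a vector bundle of rank $r$ and $y$ is a section of the associated bundle $W(E)$ which takes its values in $Y$ when written in a local basis of $E$.

$\bullet$ There is an integer $m\geq 1$ such that, for every field $L\supset K$, every point of $Y(L)$ lifts to $\GL_r(L')$ for a Galois extension $L'/L$ of degree dividing $m$. (Take $m=m_0!$, where $m_0$ bounds the degrees of the fibres of $Y'\to Y$.)

\noindent If $R$ is an affinoid algebra, the first point, Kiehl's theorem and relative GAGA~\cite{Ko} identify the analytic $G$-torsors on the spectrum of $R$, or on the projective line over it, with the algebraic $G$-torsors on $\Spec R$, or on $\PP^1_R$. The first point also allows us to glue $G$-torsors along finite affinoid coverings.

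\smallskip
\noindent{\it The space of norms}. ---
Let $L'$ be a complete extension of $K$, and let $\sn$ be the set of ultrametric norms on $V\otimes L'$ that admit an orthogonal basis. Any two of them, $N$ and $N'$, have a common orthogonal basis $(e_i)$. The formula
$$d(N,N')^2=\sum_i\big(\log N(e_i)-\log N'(e_i)\big)^2$$
defines a distance which makes $\sn$ a Euclidean building, possibly not complete (see~\cite{Pa}). The midpoint $M$ of $N$ and $N'$ is the norm for which $(e_i)$ is orthogonal and $M(e_i)^2=N(e_i)N'(e_i)$. It satisfies the Bruhat--Tits inequality
\begin{equation}\label{CN}
d(M,N'')^2\leq \tfrac12 d(N,N'')^2+\tfrac12 d(N',N'')^2-\tfrac14 d(N,N')^2,\quad\text{for all $N''\in\sn$.}
\end{equation}
Each $N\in\sn$ induces a tensor norm on $W\otimes L'$, also denoted by $N$. The basis of $W\otimes L'$ built from $(e_i)$ is orthogonal for $N$, $N'$ and $M$, so that
\begin{equation}\label{convex}
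M(y)^2\leq N(y)N'(y),\quad\text{for all $y\in W\otimes L'$.}
\end{equation}

The next proof combines this convexity, familiar from Kempf--Ness theory, with an approximate form of the fixed point lemma of Bruhat and Tits~\cite[\S3.2]{BT}.

\begin{lemm}\label{bounded}
There exists $c>0$ such that, for every complete extension $L$ of $K$ and every $y\in Y(L)$, one can find $\gamma\in\GL_r(L)$ with $|\gamma y|\leq c$.
\end{lemm}

\begin{proof}
Choose a Galois extension $L'/L$ of degree dividing $m$, and $\gamma_0\in\GL_r(L')$ with $y=\gamma_0y_0$. The group $\Gamma=\Gal(L'/L)$ acts isometrically on $\sn$, by $\sigma N=N\circ\sigma^{-1}$. Let
$$\sn_y=\{N\in\sn,\ N(y)\leq |y_0|\}.$$
This set contains the norm $N_0:v\mapsto|\gamma_0^{-1}v|$. It is stable under $\Gamma$, because $\Gamma$ fixes $y$, and under midpoints, by (\ref{convex}).

The function $f(N)=\max_{\sigma\in\Gamma}d(N,\sigma N_0)^2$ is $\Gamma$-invariant. Let $f_0$ be its infimum on $\sn_y$, and pick $N\in\sn_y$ with $f(N)\leq f_0+\frac14$. If $\sigma\in\Gamma$ and $M$ is the midpoint of $N$ and $\sigma N$, then (\ref{CN}) gives
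$$f_0\leq f(M)\leq f(N)-\tfrac14 d(N,\sigma N)^2.$$
Hence $d(N,\sigma N)\leq 1$. In particular $N(\sigma v)\leq 3N(v)$, for all $\sigma\in\Gamma$ and $v\in V\otimes L'$.

Now restrict $N$ to $V\otimes L$. As $L$ is complete, this space has a $|\varpi|$-orthogonal basis $(e_i)$, cf.~\cite[\S2.6]{BGR}, which we rescale so that $|\varpi|\leq N(e_i)\leq 1$. Let $\|\cdot\|$ be the sup norm on $V\otimes L'$ in this basis. We have $N\leq\|\cdot\|$ on $V\otimes L'$, and $N\geq|\varpi|^2\|\cdot\|$ on $V\otimes L$.

Every non-zero element of $V\otimes L'$ is a multiple of a vector $v$ that satisfies $\|v\|=1$ and has a coordinate equal to $1$. The vector $\Tr v=\sum_\sigma\sigma v$ then lies in $V\otimes L$ and has a coordinate equal to $[L':L]$. Therefore
$$|m\varpi^2|\leq N(\Tr v)\leq 3N(v).$$
Set $\kappa=|m\varpi^2|/3$; this is non-zero since $K$ has characteristic $0$. We have shown that $\kappa\|\cdot\|\leq N\leq\|\cdot\|$ on $V\otimes L'$. So the $e_i$ have norm $\leq 1$ for $N$, and the vectors of the dual basis have norm $\leq\kappa^{-1}$. It follows that the coordinates of $y$ in the basis built from $(e_i)$ are bounded by $\kappa^{-w}N(y)$, and $c=\kappa^{-w}|y_0|$ works.
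\end{proof}

\section{Torsors on the disc}

Let $F$ be a complete extension of $K$. Set $T=F\langle t\rangle$ and $T^+=\so_F\langle t\rangle$, and let $\sh$ be the completion of $\Frac T$ for the Gauss norm. Lemma~\ref{bounded} provides a good basis over $\sh$. The following variant of the Birkhoff factorization turns it into a basis over $T$, with the same bound.

\begin{lemm}\label{birkhoff}
We have $\GL_r(\sh)=\GL_r(\so_\sh)\cdot\GL_r(T)$.
\end{lemm}

\begin{proof}
Let $\gamma\in\GL_r(\sh)$. The coset $\GL_r(\so_\sh)\gamma$ is open, so we may assume that $\gamma$ has entries in $\Frac T$. After multiplying by a common denominator of norm $1$ and by a constant, we may assume that its entries are in $T^+$. By Weierstrass preparation, $\det\gamma$ is the product of a unit of $T$ and a monic polynomial $h\in\so_F[t]$.

The module $\Lambda=(T^+)^r\cap\gamma T^r$ contains $h(T^+)^r$. The quotient $D=(T^+)^r/\Lambda$ is thus finitely generated over $\so_F$, by Weierstrass division. It has no $\so_F$-torsion, so it is free over $\so_F$, and it has the free resolution
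$$0\to D\otimes_{\so_F}T^+\xrightarrow{\ t\otimes 1-1\otimes t\ }D\otimes_{\so_F}T^+\to D\to 0.$$
By Schanuel's lemma, $\Lambda$ is a finitely generated projective $T^+$-module of rank $r$. The ideal $\mathfrak m_FT^+$ lies in the Jacobson radical of $T^+$, and $T^+/\mathfrak m_FT^+=k_F[t]$ is a principal ideal domain. Hence $\Lambda$ is free.

Write $\Lambda=u(T^+)^r$. Both $u$ and $hu^{-1}$ have entries in $T^+$, and $|h|=1$, so $u\in\GL_r(\so_\sh)$. Finally $uT^r=\Lambda[\frac1\varpi]=\gamma T^r$, so $u^{-1}\gamma\in\GL_r(T)$.
\end{proof}

\begin{prop}\label{disc}
Theorem~\ref{ball} holds if $G$ is reductive and $n=1$.
\end{prop}

\begin{proof}
We use the notation of \S\ref{tensors} and begin by defining $\rho$. The action of $\GL_r$ gives a surjection from $\mathfrak{gl}_r\otimes\so_Y$ onto the tangent bundle of $Y$. It splits, since $Y$ is affine. The total space of the tangent bundle is closed in $W\times W$, so there is a polynomial map $\theta:W\times W\to\mathfrak{gl}_r$, defined over $K$, such that
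$$\theta(y,v)\cdot y=v,\quad\text{if $y\in Y$ and $v$ is tangent to $Y$ at $y$.}$$
Let $c$ be the constant of Lemma~\ref{bounded}. Choose $c'\geq 1$ such that $|\theta(y,v)|\leq c'$ whenever $|y|,|v|\leq c$, over any complete extension of $K$. Let $\omega=|p|^{1/(p-1)}$ if $p>0$ and $\omega=1$ if $p=0$, so that $|j!|\geq\omega^j$ for all $j$. Take any $\rho\in|K^*|$ with $\rho<\omega/c'$.

Let $P=(E,y)$ be a $G$-torsor on $\B^1_F$. As $T$ is a principal ideal domain, $E$ is free, and $P$ is given by an element $y\in Y(T)$, up to the action of $\GL_r(T)$. Apply Lemma~\ref{bounded} with $L=\sh$, and then Lemma~\ref{birkhoff}. Since $\GL_r(\so_\sh)$ preserves the norm of $W\otimes\sh$, we can arrange that $|y|\leq c$.

The derivative $y'=dy/dt$ then satisfies $|y'|\leq c$. Hence the matrix $a=\theta(y,y')\in\mathfrak{gl}_r(T)$ satisfies $|a|\leq c'$ and $y'=a\cdot y$. The formal solution of $\gamma'=a\gamma$, $\gamma(0)=1$, is
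$$\gamma=\sum_{j\geq 0}a_j(0)\frac{t^j}{j!},\quad\text{where $a_0=1$ and $a_{j+1}=a_j'+a_ja$.}$$
By induction $|a_j|\leq (c')^j$. So $\gamma$ converges on $\B^1_F(\rho)$, and it is invertible there because $|\gamma-1|\leq\rho c'/\omega<1$. The series $y(t)$ and $\gamma(t)\,y(0)$ solve the same linear differential equation, with the same initial value. They are therefore equal, and $\gamma$ is an isomorphism from $P_0\times\B^1_F(\rho)$ onto the restriction of $P$.
\end{proof}

\section{Two applications of Horrocks' theorem}

To pass to higher dimension, we use the following version of Horrocks' theorem, due to \v{C}esnavi\v{c}ius and Fedorov~\cite[Th.\,4.2]{CF}. We only need it for split groups, and for groups that come from a totally isotropic group over a subfield of $R$.

\begin{theo}\label{horrocks}
Let $R$ be a commutative ring and $H$ a reductive group scheme over $R$ (with connected fibres) whose adjoint group is totally isotropic. An $H$-torsor on $\PP^1_R$ that is trivial along the section at infinity is trivial on $\Spec R[t]$.
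\end{theo}

The first application reduces triviality on a ball to triviality at one point. The method is that of the case $H=\GL_r$, cf.~\cite{Lu77}. Let $T_n=F\langle x_1,\dots,x_n\rangle$, and let $\sh_n$ be the completion of $\Frac T_n$, that is, the completed residue field of the Gauss point of $\B^n_F$.

\begin{prop}\label{gauss}
Let $H$ be a totally isotropic reductive group over $F$, and let $Q$ be an $H$-torsor on $\B^n_F$. If $Q(\sh_n)\neq\emptyset$, then $Q$ is trivial.
\end{prop}

\begin{proof}
Let $\sh'\subset\sh_n$ be the union of the rings $T_n\langle 1/h\rangle$, for $h\in\so_F[x_1,\dots,x_n]$ of norm $1$. An element of norm $1$ of one of these rings has non-zero reduction, so it becomes invertible when $h$ is replaced by a suitable multiple. Hence $\sh'$ is a dense subfield of $\sh_n$. It is henselian, since its ring of integers is a filtered union of $\varpi$-adically complete rings. A smooth variety over a henselian field has a rational point as soon as it has one over the completion. Thus $Q(\sh')\neq\emptyset$, which means that $Q$ is trivial on $U=\{|h|=1\}$, for some $h$.

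We can assume that the reduction $\bar h$ is not constant. After a change of variables $x_i\mapsto x_i+x_n^{N_i}$, for $i<n$, it is monic in $x_n$ up to a scalar. As $U$ only depends on $\bar h$, we can take $h$ itself monic in $x_n$, of positive degree. Then $\B^{n-1}_F\times\PP^1$ is the union of the two affinoids
$$\{|h|\leq 1\}=\B^n_F\quad\text{and}\quad\{|h|\geq 1\}.$$
They meet along $U$, and the second one contains the section at infinity. Gluing $Q$ with the trivial torsor, we obtain an $H$-torsor $\widetilde Q$ on $\PP^1_R$, with $R=T_{n-1}$, together with a section $s$ at infinity.

The finite \'etale covering $\widetilde Q/H^\circ$ of $\PP^1_R$ comes from $\Spec R$, since the projective line is geometrically simply connected. So the image of $s$ extends to a section of this covering, whose inverse image in $\widetilde Q$ is an $H^\circ$-torsor, trivial at infinity. By Theorem~\ref{horrocks}, it has a section over $R[x_n]$, and a fortiori over $T_n$.
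\end{proof}

The second application will serve to compare trivializations on different balls. The next lemma is proved by the induction that Brewer and Costa~\cite{BrC} use for projective modules. More general results on torsors over valuation rings are due to Guo and Liu~\cite{GL}.

\begin{lemm}\label{bezout}
Let $R$ be a B\'ezout domain of Krull dimension $\leq 1$, and let $G$ be a split connected reductive group over $\Z$. A generically trivial $G$-torsor $P$ on $\Spec R[x_1,\dots,x_n]$ is trivial.
\end{lemm}

\begin{proof}
Suppose first that $n=0$, and let $B$ be a Borel subgroup of $G$. The scheme $P/B$ is projective over $R$ and has a point over $\Frac R$. As $R$ is a B\'ezout domain, this point extends to $R$. So $P$ comes from a $B$-torsor. The latter is trivial, because $B$ is a successive extension of copies of $\Gm$ and $\Ga$, and $\mathrm{Pic}\,R=0$.

If $n\geq 1$, let $R'$ be the localization of $R[x_n]$ at the monic polynomials. It is again a B\'ezout domain of dimension $\leq 1$, see \cite{BrC,LR}. By induction, $P$ is trivial over $R'[x_1,\dots,x_{n-1}]$, hence over $R[x_1,\dots,x_n][1/h]$ for some monic $h\in R[x_n]$. It therefore extends to a torsor on the projective line over $R[x_1,\dots,x_{n-1}]$ that is trivial at infinity, and Theorem~\ref{horrocks} applies.
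\end{proof}

\begin{coro}\label{factor}
If $G$ is a split connected reductive group over $\Z$, and $x=(x_1,\dots,x_n)$, then
$$G(C\langle x\rangle)=G(\so_C\langle x\rangle)\cdot G(C[x]).$$
\end{coro}

\begin{proof}
Let $\gamma\in G(C\langle x\rangle)$. The ring $\so_C\langle x\rangle$ is the $\varpi$-adic completion of $\so_C[x]$. By the Beauville--Laszlo theorem (\cite{BeL}; see \cite[Lemma~2.2.11]{BoC} for torsors), we can use $\gamma$ to glue the trivial torsors over $C[x]$ and $\so_C\langle x\rangle$ into a $G$-torsor over $\so_C[x]$. By Lemma~\ref{bezout}, applied to $R=\so_C$, this torsor has a section. Such a section is a pair $(v,u)\in G(C[x])\times G(\so_C\langle x\rangle)$ with $\gamma v=u$.
\end{proof}

\section{Computation of $H^1(\A^n,A)$}

In this section $p>0$, and $A$ is an abelian variety of dimension $g$ over $C$. We compare $A$ with its Lie algebra by means of the logarithm, following Fargues~\cite{Fa}. This technique is used by Gerth~\cite{Ge} on proper spaces, and by Gilles and Junger~\cite{GJ} for $\Gm$ on Stein spaces.

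For a commutative analytic group $Z$, let $Z_\Q$ be the \'etale sheaf $Z\otimes\Q$. If $Z=A$ or $\Gm$, multiplication by a non-zero integer is a finite \'etale covering of $Z$, which gives an exact sequence
\begin{equation}\label{kummer}
0\to Z_\tors\to Z\to Z_\Q\to 0,
\end{equation}
where $Z_\tors$ is a constant sheaf. We will use the following facts from \cite[\S4.2, \S5.2, Th.\,5.3.1]{Be93}:

$\bullet$ the \'etale cohomology of a sheaf of $\Q$-vector spaces is that of its restriction to the underlying topological space, whose stalks are the Galois invariants of the geometric stalks;

$\bullet$ on a compact space, cohomology commutes with filtered colimits;

$\bullet$ for a morphism of compact spaces, the geometric stalks of the higher direct images of an abelian sheaf are the cohomology groups of the geometric fibres.

\noindent Closed balls are contractible~\cite{Be90}, so constant sheaves of $\Q$-vector spaces have no higher cohomology on them.

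\begin{lemm}\label{rational}
If $Z=A$ or $\Gm$, then $H^1(\B^n_C,Z_\Q)=0$.
\end{lemm}

\begin{proof}
For $\Gm$, this holds because Tate algebras are factorial. Raynaud's uniformization~\cite{BoL} gives exact sequences
$$0\to\Z^h\to E\to A\to 0,\qquad 0\to\Gm^h\to E\to A'\to 0,$$
in which $A'$ is an abelian variety with good reduction. As $H^2(\B^n_C,\Q)=0$, we may assume that $A$ has good reduction $\widetilde A$.

Let $\widehat A\subset A$ be the kernel of reduction, an open subgroup. The logarithm identifies $\widehat A_\Q$ with $\Lie A\otimes\so$, which is acyclic on $\B^n_C$. It remains to prove that $H^1(\B^n_C,\sr)=0$, where $\sr=(A/\widehat A)\otimes\Q$. We fibre the ball by discs, as van der Put does for quotients of $\so$ (see~\cite[\S1]{KST}).

The sheaf $\sr$ makes sense on a ball over any complete extension of $C$. If $x$ is a point of such a ball, let $k(x)$ be the residue field of its completed residue field $\sh(x)$. Reduction identifies the geometric stalk of $\sr$ at $x$ with $\widetilde A(\overline{k(x)})\otimes\Q$. Indeed, injectivity holds because $\widehat A$ is open. Surjectivity holds because $A$ has a smooth model, while the local rings of good analytic spaces and their valued residue fields are henselian~\cite[\S2.1, \S2.3]{Be93}.

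Consider first the disc $\B^1_F$, with $F$ algebraically closed. Each $k(x)$ is either $k_F$ or a field of rational functions in one variable over $k_F$. As $\widetilde A$ contains no rational curve, its points over the perfect closure of $k(x)$ are defined over $k_F$. The restriction of $\sr$ to the topological space $\B^1_F$ is therefore the constant sheaf $\widetilde A(k_F)\otimes\Q$, and
$$H^0(\B^1_F,\sr)=\widetilde A(k_F)\otimes\Q,\qquad H^i(\B^1_F,\sr)=0\quad\text{for $i\geq 1$.}$$
Now let $\pi:\B^n_C\to\B^{n-1}_C$ be the projection. The description of the stalks shows that the pullback of $\sr$ to a geometric fibre of $\pi$ is the sheaf $\sr$ of that fibre. Hence $\sr\to\mathrm{R}\pi_*\sr$ is an isomorphism, and we conclude by induction on $n$.
\end{proof}

Let $\so_0(X)$ be the space of analytic functions on $X$ that vanish at the origin; thus $\so_0(\A^n)\simeq\so(\A^n)/C$.

\begin{lemm}\label{sequence}
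If $Z=A$ or $\Gm$, there is an exact sequence
$$0\to\Lie Z\otimes_C\so_0(\A^n)\xrightarrow{\ \delta\ }H^1(\A^n,Z_\tors)\to H^1(\A^n,Z)\to 0,$$
compatible with pullback by analytic maps $\A^{n'}\to\A^n$ that preserve the origin.
\end{lemm}

\begin{proof}
Define $\exp:\Lie Z\otimes\so\to Z_\Q$ by $f\mapsto p^{-k}\exp(p^kf)$, where $k$ is chosen locally, large enough. Pulling back invariant forms gives a map $d\log$ from $Z_\Q$ to the sheaf of closed $1$-forms with values in $\Lie Z$. Its kernel is the constant sheaf $Z(C)\otimes\Q$, and $d\log\circ\exp=d$. If $X$ is $\A^n$ or an open ball centred at the origin, closed $1$-forms on $X$ are exact. Hence
\begin{equation}\label{H0}
H^0(X,Z_\Q)=\big(Z(C)\otimes\Q\big)\oplus\exp\big(\Lie Z\otimes\so_0(X)\big).
\end{equation}

Next, $H^1(\A^n,Z_\Q)=0$. Indeed, by Lemma~\ref{rational}, a $Z_\Q$-torsor has a section $s_k$ on the open ball $U_k$ of radius $k$, for each $k\geq 2$. By (\ref{H0}), we can modify $s_3,s_4,\dots$ in turn, by constants and exponentials of polynomials, so that $s_{k+1}=s_k+\exp(f_k)$ with $|f_k|\leq 1/k$ on $U_{k-1}$. The sections $s_j+\exp(\sum_{k\geq j}f_k)$ then glue.

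Finally, every analytic map $\A^n\to Z$ is constant (see \cite{Ch} for abelian varieties), and $Z(C)\to Z(C)\otimes\Q$ is onto. So the cohomology sequence of (\ref{kummer}) reduces to the one in the statement.
\end{proof}

The next proof uses that $H^1(\A^n,\Gm)=0$. This is classical, and is also a case of Theorem~\ref{main}~(i), whose proof does not depend on this section.

\begin{prop}\label{abelian}
We have $H^1(\A^n,A_\tors)\simeq\so_0(\A^n)^{2g}$ and $H^1(\A^n,A)\simeq\so_0(\A^n)^g$.
\end{prop}

\begin{proof}
Lemma~\ref{sequence}, for $Z=\Gm$, gives a functorial isomorphism\footnote{This is the counterpart, with discrete coefficients, of the degree $1$ case of the computation of the pro-\'etale cohomology of $\A^n$ by Colmez and Nizio\l~\cite{CN}.} $\so_0(\A^n)\simeq H^1(\A^n,\mu_\infty)$. Choose isomorphisms $A_\tors\simeq\mu_\infty^{2g}$ and $\Lie A\simeq C^g$. This proves the first claim, and turns the map $\delta$ attached to $A$ into an injective additive map
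$$\delta:\so_0(\A^n)^g\to\so_0(\A^n)^{2g},$$
defined for all $n$ and compatible with pullbacks.

An element $f$ of the source is a map $\A^n\to\A^g$ preserving the origin, and is the pullback by $f$ of the identity of $\A^g$. So $\delta(f)=\phi\circ f$, where $\phi=\delta(\mathrm{id}):\A^g\to\A^{2g}$. The additivity of $\delta$, applied to the two projections $\A^g\times\A^g\to\A^g$, shows that $\phi$ is additive. Being analytic, and the characteristic being $0$, the map $\phi$ is linear. It is injective because $\delta$ is. Hence $H^1(\A^n,A)\simeq\Coker(\phi)\otimes_C\so_0(\A^n)$, and $\Coker(\phi)$ has dimension $g$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{ball}}

\subsection{Closed balls}
We start with Theorem~\ref{ball}. Let $H=\Aut(P_0)$, and let $Q$ be the $H$-torsor $\Isom(P_0\times\B^n_F,P)$. We have to show that $Q$ is trivial on $\B^n_F(\rho)$.

Assume first that $G$ is reductive, so that $H$ is too. We take the radius $\rho$ of Proposition~\ref{disc}, which settles the case $n=1$, and argue by induction on $n$. Let $n\geq 2$, and let $F'$ be the completed residue field of the Gauss point of $\B^{n-1}_F(\rho)$. The fibre of $\B^n_F\to\B^{n-1}_F$ over this point is $\B^1_{F'}$.

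By Proposition~\ref{disc}, applied over $F'$, the torsor $P$ is constant on $\B^1_{F'}(\rho)$. Its fibre at the origin of this disc is isomorphic to $P_0\otimes_FF'$, by the induction hypothesis applied to $\B^{n-1}_F\times\{0\}$. Hence $Q$ is trivial on $\B^1_{F'}(\rho)$. In particular it is trivial at the Gauss point of this disc, which is also the Gauss point of $\B^n_F(\rho)$. Since $\rho\in|K^*|$, the ball $\B^n_F(\rho)$ is isomorphic to $\B^n_F$, and Proposition~\ref{gauss} shows that $Q$ is trivial on it.

For a general affine $G$, take the radius attached to $G/R_u(G)$. By the reductive case, $Q/R_u(H)$ is trivial on $\B^n_F(\rho)$, so $Q$ comes from an $R_u(H)$-torsor on this ball. The group $R_u(H)$ is a successive extension of copies of $\Ga$, and $H^1(\B^n_F(\rho),\so)=0$. So this torsor is trivial, which proves Theorem~\ref{ball}.

\subsection{Passage to the limit}
Let $G$ be an affine group over $C$, and let $P$ be a $G$-torsor on $\A^n$. Set $B_k=\B^n_C(|\varpi|^{-k})$, for $k\geq 0$. Theorem~\ref{ball}, with $K=C$, applied to the ball of radius $\rho^{-1}|\varpi|^{-k}$, shows that $P$ has a section $s_k$ on $B_k$.

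Suppose that $G$ is connected and reductive. Choose a split model of $G$ over $\Z$, embedded in some $\GL_r$, and write $\so^+(B_k)$ for the ring of functions bounded by $1$ on $B_k$. We modify $s_1,s_2,\dots$ in turn, as follows. By Corollary~\ref{factor}, we have on $B_k$
$$s_{k+1}=s_ku_kv_k,\quad\text{with $u_k\in G(\so^+(B_k))$ and $v_k\in G(C[x])$.}$$
Moving the constant $u_k(0)$ into $v_k$, we can assume that $u_k(0)=1$. Since $v_k$ is defined on all of $\A^n$, we can replace $s_{k+1}$ by $s_{k+1}v_k^{-1}$. Then $s_{k+1}=s_ku_k$.

The entries of $u_k-1$ are bounded by $1$ on $B_k$ and vanish at the origin, so
$$|u_k-1|\leq|\varpi|^{k-j}\quad\text{on $B_j$, for $j\leq k$.}$$
The product $u_ju_{j+1}u_{j+2}\cdots$ thus converges in $G(\so^+(B_j))$. The sections $s_ju_ju_{j+1}\cdots$, for $j\geq 0$, are compatible and define a section of $P$ on $\A^n$.

If $G$ is only connected, the above shows that $P$ comes from an $R_u(G)$-torsor, which is trivial because $H^1(\A^n,\so)=0$. In general, the finite covering $P/G^\circ$ is trivial on each $B_k$. Its sections through a given point above the origin are unique, so they glue, and $P$ comes from a $G^\circ$-torsor. This proves Theorem~\ref{main}~(i).

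\subsection{Groups that are not affine}
Let now $p>0$, and let $G$ be a connected algebraic group over $C$. By the theorems of Chevalley and Rosenlicht~\cite{Ro}, there is an exact sequence $1\to L\to G\to A\to 1$ with $L$ connected and affine, and the neutral component $Z$ of the centre of $G$ maps onto $A$.

We claim that $H^1(\A^n,Z)\to H^1(\A^n,A)$ is onto. The group $(Z\cap L)(C)$ has a divisible subgroup of finite index. It follows that $Z_\tors\to A_\tors$ is onto, and that its kernel is the sum of a divisible group and a finite group. So there is a homomorphism $A_\tors\to Z_\tors$ whose composite with the projection is multiplication by a non-zero integer. Now $H^1(\A^n,A_\tors)$ is divisible, by Proposition~\ref{abelian}, and maps onto $H^1(\A^n,A)$, by Lemma~\ref{sequence}. This proves the claim, and with it the surjectivity of $H^1(\A^n,G)\to H^1(\A^n,A)$.

For injectivity, fix $\alpha\in H^1(\A^n,A)$ and a $Z$-torsor $S$ with image $\alpha$. Let $P$ be a $G$-torsor with image $\alpha$. As $Z$ is central, the contracted product $P\times^ZS^{-1}$ is a $G$-torsor, and its image in $H^1(\A^n,A)$ is zero. It therefore comes from an $L$-torsor, and is trivial by Theorem~\ref{main}~(i). So $P\simeq G\times^ZS$, whatever the choice of $P$.

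Thus $H^1(\A^n,G)\simeq H^1(\A^n,A)$, and Proposition~\ref{abelian} completes the proof of Theorem~\ref{main}~(ii).

\end{document}
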